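\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{A law of large numbers for jeu de taquin, reduced words and subvarieties of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\Dfn}[1]{\emph{#1}}
\newcommand{\PP}{\mathbf{P}}\newcommand{\EE}{\mathbf{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Sch}{\mathfrak{S}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\maketitle

\begin{abstract}
Combining the Khovanskii--Teissier inequality with a Gaussian smoothing that leaves degrees unchanged, we show that the class of every irreducible subvariety of a Grassmannian is concentrated near a single Young diagram, with Gaussian tails. It follows that the jeu de taquin rectification of a random standard tableau of any skew shape obeys a law of large numbers. So do the Edelman--Greene tableau of a random reduced word of any permutation, and the coefficients in the product of a Schubert polynomial with a Schur polynomial.
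\end{abstract}

\section{Introduction}

We show in this article that jeu de taquin, applied to a large random tableau, has an almost deterministic outcome. Rubey~\cite{Rubey} used jeu de taquin slides to explain a content formula for skew shapes due to Billey, Jockusch and Stanley~\cite{BJS}. That formula belongs to the theory of reduced words, where skew shapes correspond to $321$-avoiding permutations. Both skew tableaux and reduced words can be turned into tableaux of straight shape, by rectification and by Edelman--Greene insertion respectively. For a uniformly random input, the resulting shape $\lambda$ is distributed according to coefficients for which there is in general no closed formula. We nevertheless prove that
\begin{equation}\label{eq:main}
\PP\bigg(\Big|\sum_{\rho\in\lambda}c(\rho)^j-\EE\sum_{\rho\in\lambda}c(\rho)^j\Big|\ge t\,n^{j+1}\bigg)\le C_j\,e^{-t^2/C_j}\qquad(t\ge0),
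\end{equation}
where $n$ is the linear size of the input and $C_j$ depends on $j$ alone. The only property of the coefficients that we need is that they describe an irreducible variety. The terms involved are as follows.

\begin{dfn}
The \Dfn{content} of a cell $\rho=(r,s)$ of a partition $\lambda$ is $c(\rho)=s-r$. Let $D_c(\lambda)$ be the number of cells of content $c$. These numbers determine $\lambda$. Let $f^\lambda$ be the number of standard Young tableaux of shape $\lambda$. For such a tableau $T$, let $T_{\le i}$ be the shape formed by the entries $1,\dots,i$.

Let $\Gr(k,n)$, with $1\le k<n$, be the Grassmannian of $k$-planes in $\mathbb C^n$. For $\lambda$ contained in the $k\times(n-k)$ rectangle, $X_\lambda$ is the Schubert variety of \emph{dimension} $|\lambda|$ indexed by $\lambda$. A closed subvariety $Y\subseteq\Gr(k,n)$ of dimension $d$ has homology class
\[
[Y]=\sum_{|\lambda|=d}a_\lambda[X_\lambda],\qquad a_\lambda\ge0,
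\]
and degree $\deg Y=\sum a_\lambda f^\lambda$.

The \Dfn{random shape of $Y$} is the partition $\lambda$ with law
\[
\PP_Y(\lambda)=a_\lambda f^\lambda/\deg Y.
\]
The \Dfn{random tableau of $Y$} is a uniformly random standard tableau of this random shape.
\end{dfn}

\begin{thm}\label{t:main}
Let $Y\subseteq\Gr(k,n)$ be irreducible.
\begin{itemize}
\item[(i)] For every $j\ge0$, the random shape of $Y$ satisfies Inequality~\eqref{eq:main}, with a constant $C_j$ independent of $Y$, $k$ and $n$.
\item[(ii)] For every $\varepsilon>0$ there is a constant $C$, depending only on $\varepsilon$, such that with probability at least $1-Ce^{-n^2/C}$ the random tableau $T$ of $Y$ satisfies
\[
\big|D_c(T_{\le i})-\EE D_c(T_{\le i})\big|\le\varepsilon n\qquad\text{for all $c$ and $i$.}
\]
\end{itemize}
\end{thm}

\begin{cor}\label{c:main}
Both conclusions hold for the following random tableaux and their shapes:
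\begin{itemize}
\item[(a)] the rectification of a uniformly random standard tableau of any skew shape $\alpha/\beta$, with $\alpha$ contained in the $k\times(n-k)$ rectangle;
\item[(b)] the Edelman--Greene recording tableau of a uniformly random reduced word of any permutation $w\in S_m$, with $n=2m$;
\item[(c)] a standard tableau chosen with probability proportional to the coefficient of the Schubert polynomial $\Sch_w$ in $\Sch_u\cdot s_\lambda(x_1,\dots,x_k)$, where $\lambda$ is its shape. Here $u,w\in S_n$ are arbitrary, provided that these coefficients are not all zero.
\end{itemize}
\end{cor}

The sum in \eqref{eq:main} can be of order $n^{j+2}$. For $j\ge1$, the scale $n^{j+1}$ is that of Kerov's central limit theorem for Plancherel diagrams with about $n^2$ cells~\cite{IO}. Irreducibility cannot be dropped, as a union of two very different Schubert varieties of comparable degree shows. The theorem is therefore also an obstruction: if two macroscopically different shapes each carry a proportion $e^{-o(n^2)}$ of the degree of a class, then no multiple of that class is represented by an irreducible variety.

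Laws of large numbers for diagrams go back to Logan and Shepp~\cite{LS} and Vershik and Kerov~\cite{VK}. The closest earlier result is due to Biane~\cite{Biane}, who proved concentration for restrictions and outer products of irreducible representations of symmetric groups. In our terms, this covers linear sections of Schubert varieties and products of Schubert varieties, and so includes skew shapes that are disjoint unions of two straight shapes. \'Sniady~\cite{Sniady} found the fluctuations, and Bufetov and Gorin~\cite{BG} treated classical Lie groups. These proofs start from exact formulas for characters. Limit shapes of skew tableaux themselves, before rectification, were studied by Sun~\cite{Sun} and Gordenko~\cite{Gordenko}. For the longest permutation the Edelman--Greene shape is a fixed staircase, and the limit of the tableau is the starting point of the theory of random sorting networks~\cite{PR,AHRV,Dauvergne}. To our knowledge, (a), (b) and (c) are new in the generality stated.

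The idea that irreducibility should make multiplicities log-concave is due to Okounkov~\cite{Ok1,Ok2}; see also Huh~\cite{Huh}. Okounkov's theorem concerns a fixed group and large weights, whereas here the rank grows with the diagram. Littlewood--Richardson coefficients themselves are not log-concave~\cite{CDW}.

\begin{rmk}
Theorem~\ref{t:main} places the tableau near its mean, but does not compute the mean. Along any sequence of varieties, a subsequence therefore has a deterministic scaling limit. We do not identify this limit, and we make no claim about the trajectories of the individual wires of a reduced word.
\end{rmk}

\section{A proof of Inequality~\ref{eq:main}}

The argument has two steps. In the first, we attach to $Y$ a polynomial $W_Y$ in $n$ real variables that is log-concave on a cone, and we integrate it against a Gaussian measure. The Gaussian noise has no effect at all on the weight of a shape $\lambda$, while the moments of the variables determine $\lambda$. In the second step, we show that almost all of the mass lies where log-concavity is available, so that the moments are concentrated.

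For a vector $x$ put $\Delta(x)=\prod_{r<s}(x_r-x_s)$. We split a vector $y$ of length $n$ into $y'=(y_1,\dots,y_k)$ and $y''=(y_{k+1},\dots,y_n)$. Let $\Fl$ be the variety of complete flags $F_1\subset\dots\subset F_n=\mathbb C^n$, let $\pi\colon\Fl\to\Gr(k,n)$ send a flag to $F_k$, and let $\xi_i$ be the first Chern class of $(F_i/F_{i-1})^*$. We use the following standard facts~\cite{Brion,FP}.
\begin{itemize}
\item[(F1)] Every symmetric polynomial in $\xi_1,\dots,\xi_n$ without constant term vanishes, and $\xi_i^n=0$.
\item[(F2)] The class $y\cdot\xi=\sum y_i\xi_i$ is nef if $y_1\ge\dots\ge y_n$.
\item[(F3)] For any polynomial $g$,
\[
\pi_*g(\xi)=\frac{1}{\Delta(\xi')\Delta(\xi'')}\sum_{v\in S_k\times S_{n-k}}\sgn(v)\,g(v\xi).
\]
Moreover, $\int_{X_\lambda}s_\mu(\xi')$ is $1$ if $\mu=\lambda$ and $0$ otherwise.
\end{itemize}
Define
\[
V_Y(y)=\int_{\pi^{-1}(Y)}e^{y\cdot\xi},\qquad W_Y(y)=V_Y(y)\,\Delta(y')\,\Delta(y''),
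\]
and write $V_\lambda$ and $W_\lambda$ when $Y=X_\lambda$. The $V_\lambda$ are among the degree polynomials studied by Postnikov and Stanley~\cite{PS}.

\begin{lem}\label{l:volume}
We have $W_Y=\sum a_\lambda W_\lambda$. The polynomial $W_Y$ is symmetric in $y'$ and in $y''$, and has degree at most $2n$ in each variable. If $Y$ is irreducible, then $W_Y$ is non-negative and log-concave on the cone $y_1\ge\dots\ge y_n$.
\end{lem}

\begin{proof}
The polynomial $V_Y$ depends linearly on $[Y]$. By (F3) it is alternating in $y'$ and in $y''$, and by (F1) it has degree less than $n$ in each variable. This gives the first two statements.

If $Y$ is irreducible, so is $\pi^{-1}(Y)$. Let $N$ be its dimension, so that $V_Y=\int(y\cdot\xi)^N/N!$. The Khovanskii--Teissier inequality~\cite[Section~1.6]{Laz} says that on an irreducible projective variety of dimension $N\ge1$, the function $\eta\mapsto(\int\eta^N)^{1/N}$ is non-negative and concave on the nef cone. By (F2), $V_Y$ is therefore log-concave on our cone. The two remaining factors of $W_Y$ are products of linear forms that are non-negative there.
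\end{proof}

From now on $\sigma=n/200$, and $\GG$ is the measure under which $y_1,\dots,y_n$ are independent Gaussians of variance $\sigma$. The coordinates in $y'$ have mean $n$, and those in $y''$ have mean $0$. For a shape $\lambda$ and $j\ge0$ put
\[
l_r=\lambda_r+k-r,\qquad \bar p_j(\lambda)=n^{-j-1}\sum_{r=1}^k l_r^{\,j},\qquad \varphi_j(y)=\sum_{r=1}^k(y_r/n)^j.
\]
Since $0\le l_r<n$, we have $0\le\bar p_j\le1$.

\begin{thm}\label{t:smoothing}
There is a number $\kappa>0$, depending only on $k$, $n$ and $d=|\lambda|$, such that $\int W_\lambda\,d\GG=\kappa f^\lambda$. For $j\ge1$,
\begin{equation}\label{eq:moments}
\frac{\int\varphi_jW_\lambda\,d\GG}{\int W_\lambda\,d\GG}
=n\Big(200^{-j}\,\bar p_j+Q_j(\bar p_0,\dots,\bar p_{j-1})\Big),
\end{equation}
where $Q_j$ is a polynomial that does not depend on $\lambda$, and whose degree and coefficients are bounded in terms of $j$ alone.
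\end{thm}

\begin{proof}
Let $Z$ be a vector of independent Gaussians of mean $\gamma$ and variance $\sigma$, and write $|\zeta|^2=\sum\zeta_r^2$. As power series in $\zeta$,
\begin{equation}\label{eq:gauss}
\EE\Big[\Delta(Z)\,e^{Z\cdot\zeta-\sigma|\zeta|^2/2}\Big]=\Delta(\sigma\zeta)\,e^{\gamma\sum\zeta_r}.
\end{equation}
Indeed, the left side is $e^{\gamma\sum\zeta_r}\,\EE\Delta(Z+\sigma\zeta)$. The last expectation is an alternating polynomial in $\zeta$ with top degree part $\Delta(\sigma\zeta)$, and so is equal to it.

We first integrate over $y''$. Define Hermite polynomials $H_b$ by
\[
e^{y\zeta-\sigma\zeta^2/2}=\sum_{b\ge0}H_b(y)\,\zeta^b/b!.
\]
By (F1) we have $|\xi''|^2=-|\xi'|^2$. So \eqref{eq:gauss} with $\gamma=0$, followed by (F3), gives
\begin{align}
\int V_\lambda(y)\,\Delta(y'')\,d\GG(y'')
&=\int_{\pi^{-1}(X_\lambda)}\Delta(\sigma\xi'')\,e^{y'\cdot\xi'-\sigma|\xi'|^2/2}\notag\\
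&=(n-k)!\,\sigma^{\binom{n-k}2}\det\big(H_{l_s}(y_r)/l_s!\big)_{r,s=1}^k.\label{eq:hermite}
\end{align}
Hence, for a symmetric polynomial $\varphi(y')$, the integral $\int\varphi W_\lambda\,d\GG$ is a positive multiple, independent of $\lambda$ and $\varphi$, of
\[
\frac1{\prod l_r!}\int\varphi(y')\,\Delta(y')\prod_{r=1}^kH_{l_r}(y_r)\,d\GG.
\]
Now compare coefficients in \eqref{eq:gauss} with $\gamma=n$, writing its right side as a multiple of $\det(\zeta_r^{k-s}e^{n\zeta_r})$. For all integers $b_1,\dots,b_k\ge0$ we obtain
\begin{equation}\label{eq:coefficient}
\int\Delta(y')\prod_{r=1}^kH_{b_r}(y_r)\,d\GG=\sigma^{\binom k2}\,n^{\sum b_r-\binom k2}\,\Delta(b).
\end{equation}
The first claim follows from this and the formula $f^\lambda=d!\,\Delta(l)/\prod l_r!$.

Iterating the recurrence $yH_b=H_{b+1}+\sigma bH_{b-1}$ gives
\[
y^jH_b=\sum_{i=0}^j\sigma^i\,q_{ji}(b)\,H_{b+j-2i}.
\]
Here $q_{ji}$ is a polynomial of degree at most $i$ depending only on $i$ and $j$, we have $q_{jj}(b)=b(b-1)\cdots(b-j+1)$, and terms with a negative index have coefficient zero. By \eqref{eq:coefficient}, the left side of \eqref{eq:moments} is therefore
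\begin{equation}\label{eq:explicit}
\sum_{i=0}^j(200n)^{-i}\sum_{r=1}^kq_{ji}(l_r)\prod_{s\ne r}\Big(1+\frac{j-2i}{l_r-l_s}\Big).
\end{equation}

Put $p_i=\sum_rl_r^{\,i}$, and give $p_i$ weight $i+1$. We claim that for integers $e\ge0$ and $t$,
\[
\sum_{r=1}^kl_r^{\,e}\prod_{s\ne r}\Big(1+\frac t{l_r-l_s}\Big)=p_e+R(p_0,\dots,p_{e-1}),
\]
where $R$ is a polynomial of weight at most $e+1$ depending only on $e$ and $t$. This is clear for $t=0$. Otherwise, by the residue theorem, $t$ times the left side is the coefficient of $z^{-e-1}$ in
\[
\prod_{s=1}^k\Big(1+\frac t{z-l_s}\Big)=\exp\sum_{b\ge1}\frac{z^{-b}}b\sum_{s=1}^k\big(l_s^{\,b}-(l_s-t)^b\big).
\]
In the exponent, the coefficient of $z^{-b}$ is $t\,p_{b-1}$ plus a linear combination of $p_0,\dots,p_{b-2}$. The claim follows.

Since $p_i=n^{i+1}\bar p_i$, the $i$th term of \eqref{eq:explicit} is $n$ times a polynomial in $\bar p_0,\dots,\bar p_i$ whose degree and coefficients are bounded in terms of $j$. The variable $\bar p_j$ occurs only for $i=j$, where it occurs linearly with coefficient $200^{-j}$.
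\end{proof}

The polynomials $W_\lambda$ may take negative values, so the second step is to restrict them to a box. Let $z_i$ be $y_i$ minus its mean under $\GG$, and put
\[
B=\{y:|z_i|\le n/2\text{ for all }i\},\qquad K=B\cap\{y_1\ge\dots\ge y_n\}.
\]
On $B$, every coordinate of $y'$ is at least as large as every coordinate of $y''$. So $B$ is the union of the images of the convex set $K$ under $S_k\times S_{n-k}$, and Lemma~\ref{l:volume} shows that $W_\lambda\ge0$ on $B$.

\begin{lem}\label{l:tail}
Put $A_\lambda=\int_BW_\lambda\,d\GG$. Then
\[
\tfrac89A_\lambda\le\int W_\lambda\,d\GG\le\tfrac{10}9A_\lambda.
\]
Moreover, the number
\[
\hat\varphi_j(\lambda)=A_\lambda^{-1}\int_B\varphi_jW_\lambda\,d\GG
\]
differs from \eqref{eq:moments} by at most a constant depending only on $j$.
\end{lem}

\begin{proof}
A polynomial $g$ of degree at most $r$ in a Gaussian variable satisfies $\|g\|_4\le3^{r/2}\|g\|_2$, by hypercontractivity~\cite[Chapter~5]{Janson}. H\"older's inequality gives $\|g\|_2^3\le\|g\|_1\|g\|_4^2$, and so $\|g\|_2\le3^r\|g\|_1$.

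Apply this to $W_\lambda$ as a polynomial in $y_i$, with $r=2n$ and the other variables fixed. We have $\GG(|z_i|>n/2)\le2e^{-25n}$. Use H\"older's inequality with exponents $2,4,4$, and then integrate over the other variables. For every integer $b\ge0$ this yields
\begin{equation}\label{eq:tail}
\int_{|z_i|>n/2}|z_i|^b\,|W_\lambda|\,d\GG
\le2e^{-4n}\,\big(\EE z_i^{4b}\big)^{1/4}\int|W_\lambda|\,d\GG,
\end{equation}
because $9^ne^{-25n/4}\le e^{-4n}$.

Take $b=0$ and sum over $i$. The complement of $B$ then carries a proportion at most $2ne^{-4n}<1/10$ of $\int|W_\lambda|\,d\GG$. So its contribution is at most $A_\lambda/9$, which proves the first statement. In particular $A_\lambda>0$.

On $B$ we have $|\varphi_j|\le n(3/2)^j$. Outside $B$ we have $|\varphi_j|\le n(3|z_i|/n)^j$, where $i$ is chosen with $|z_i|$ maximal. By \eqref{eq:tail} with $b=0$ and $b=j$, the two averages in the second statement differ by at most $n^2e^{-4n}$ times a constant depending on $j$.
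\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
Let $\nu_Y$ and $\nu_\lambda$ be the probability measures on $K$ proportional to $W_Y\,d\GG$ and $W_\lambda\,d\GG$. Then
\[
\nu_Y=\sum_\lambda\tilde\PP(\lambda)\,\nu_\lambda,\qquad
\tilde\PP(\lambda)=\frac{a_\lambda A_\lambda}{\sum_\mu a_\mu A_\mu}.
\]
By symmetry, the mean of $\varphi_j$ under $\nu_\lambda$ is $\hat\varphi_j(\lambda)$. Theorem~\ref{t:smoothing} and Lemma~\ref{l:tail} give $\PP_Y(\lambda)\le\frac54\tilde\PP(\lambda)$ for every $\lambda$.

By Lemma~\ref{l:volume}, $\nu_Y$ is a Gaussian measure of variance $\sigma$ multiplied by a log-concave function on a convex set. This is where irreducibility enters. For such a measure, every $L$-Lipschitz function $\varphi$ with mean $m$ satisfies
\[
\int e^{s(\varphi-m)}\,d\nu_Y\le e^{\sigma L^2s^2/2}\qquad(s\in\mathbb R);
\]
see~\cite{BL}. On $K$, the function $\varphi_j$ is Lipschitz with $L=j(3/2)^{j-1}\sqrt k/n$, so $\sigma L^2$ is bounded in terms of $j$. By Jensen's inequality, the same bound on the Laplace transform holds for $\hat\varphi_j(\lambda)-m$ under $\tilde\PP$. Consequently
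\begin{equation}\label{eq:steady}
\PP_Y\big(|\hat\varphi_j-m|\ge t\big)\le\tfrac52\,e^{-t^2/(2\sigma L^2)}.
\end{equation}

Call a statistic $X(\lambda)$ \Dfn{steady} if there is a number $x$ such that $\PP_Y(|X-x|\ge t)\le Ce^{-t^2/C}$ for all $t\ge0$, with $C$ bounded in terms of $j$. After enlarging $C$, we may take $x=\EE X$. Steadiness is preserved by adding a bounded statistic, and by applying a function with bounded Lipschitz constant to boundedly many steady statistics.

We show by induction that $n\bar p_j$ is steady. The statistic $n\bar p_0=k$ is constant. If $n\bar p_0,\dots,n\bar p_{j-1}$ are steady, then so is $nQ_j(\bar p_0,\dots,\bar p_{j-1})$, because $Q_j$ has bounded Lipschitz constant on $[0,1]^j$. By \eqref{eq:moments} and Lemma~\ref{l:tail},
\[
n\bar p_j=200^j\big(\hat\varphi_j-nQ_j(\bar p_0,\dots,\bar p_{j-1})\big)+O_j(1),
\]
and this is steady by \eqref{eq:steady}.

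Finally, let $\Phi$ be the polynomial with $\Phi(0)=0$ and $\Phi(x)-\Phi(x-1)=(x-k)^j$. It has degree $j+1$, and its coefficient of $x^i$ is $O_j(n^{j+1-i})$. Summing along the rows of $\lambda$ gives
\[
\sum_{\rho\in\lambda}c(\rho)^j=\sum_{r=1}^k\big(\Phi(l_r)-\Phi(k-r)\big).
\]
Thus $n^{-j-1}\sum c(\rho)^j$ is a constant plus a linear combination of $n\bar p_1,\dots,n\bar p_{j+1}$ with bounded coefficients. It is therefore steady, which is Inequality~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)]
We begin with the full shape $\lambda$. Suppose that $|D_c(\lambda)-\EE D_c|>\varepsilon n$ for some $c$. This difference changes by at most $2$ when $c$ changes by $1$. So it keeps its sign, and has absolute value at least $\varepsilon n/2$, within distance $\varepsilon n/4$ of $c$. Put
\[
g(x)=\max\big(0,\,1-4|x-c/n|/\varepsilon\big).
\]
Then $\sum_{\rho\in\lambda}g(c(\rho)/n)$ differs from its mean by at least $\varepsilon^2n^2/32$.

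Approximate $g$ on $[-1,1]$ within $\varepsilon^2/32$ by a polynomial whose degree and coefficients are bounded in terms of $\varepsilon$. Since $|\lambda|\le n^2/4$, the corresponding sum for this polynomial differs from its mean by at least $\varepsilon^2n^2/64$. Hence there are $J$ and $\eta>0$, depending only on $\varepsilon$, such that for some $j\le J$ the sum $\sum c(\rho)^j$ differs from its mean by at least $\eta n^{j+2}$. By part (i) with $t=\eta n$, this has probability at most $Ce^{-n^2/C}$.

Now let $1\le i<d$, and let $Y_i$ be the intersection of $Y$ with $d-i$ general Pl\"ucker hyperplanes. It is irreducible by Bertini's theorem. Pieri's rule gives
\[
[Y_i]=\sum_{|\mu|=i}\Big(\sum_\lambda a_\lambda f^{\lambda/\mu}\Big)[X_\mu].
\]
So $T_{\le i}$ has the law of the random shape of $Y_i$. Apply the bound just proved to each of the fewer than $n^2$ varieties $Y_i$, add the probabilities, and enlarge $C$.
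\end{proof}

\section{Skew tableaux and reduced words}

The law $\PP_Y$ does not change when all the $a_\lambda$ are multiplied by the same positive number. In each case of Corollary~\ref{c:main}, it therefore suffices to find an irreducible variety whose class is proportional to the given coefficients.

\begin{proof}[Proof of Corollary~\ref{c:main}(a) and (c)]
Each standard tableau of shape $\lambda$ is the rectification of exactly $c^\alpha_{\beta\lambda}$ standard tableaux of shape $\alpha/\beta$, where $c^\alpha_{\beta\lambda}$ is the Littlewood--Richardson coefficient~\cite[Appendix~1]{EC2}. The Richardson variety in $\Gr(k,n)$ attached to $\beta\subseteq\alpha$ is irreducible and has class $\sum_\lambda c^\alpha_{\beta\lambda}[X_\lambda]$; see~\cite{Brion}. This proves (a).

For (c), let $R\subseteq\Fl$ be the Richardson variety attached to $u\le w$. It is irreducible, and the coefficient in question is $\int_Rs_\lambda(\xi')$. So these are the coefficients of $\pi_*[R]$. As they are not all zero, $\pi_*[R]$ is a positive multiple of the class of the irreducible variety $\pi(R)$.
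\end{proof}

For reduced words we have to construct the variety. Write the Stanley symmetric function of $w\in S_m$ as $F_w=\sum a_{w\lambda}s_\lambda$. The shapes that occur fit in the $m\times m$ square. Each standard tableau of shape $\lambda$ is the recording tableau of exactly $a_{w\lambda}$ reduced words of $w$~\cite{EG}.\footnote{Other conventions transpose the tableau or replace $w$ by $w^{-1}$. Neither affects the result.} So Corollary~\ref{c:main}(b) follows from the next theorem.

\begin{thm}\label{t:words}
For every $w\in S_m$ there is an irreducible subvariety of $\Gr(m,2m)$ whose class is a positive multiple of $\sum_\lambda a_{w\lambda}[X_\lambda]$.
\end{thm}

\begin{rmk}
Matrix Schubert varieties realise $F_w$ in \emph{codimension} $\ell(w)$, which would weight $\lambda$ by the number of tableaux of the complementary shape. Here we need \emph{dimension} $\ell(w)$. The recursion used below is the one behind Magyar's formula~\cite{Magyar}. The statement is closely related to the conjecture of Huh, Matherne, M\'esz\'aros and St.~Dizier~\cite{HMMS} that normalized Schubert polynomials are Lorentzian. Similar constructions may have appeared in work on that conjecture, and we claim no priority for this one.
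\end{rmk}

\begin{proof}
We consider irreducible closed sets $Z$ of matrices with $m$ rows that are stable under left multiplication by invertible upper triangular matrices. Let $[Z]$ denote the multidegree, where entries in row $i$ have weight $x_i$. We write $\sim$ for equality up to a positive factor. Two operations produce new sets of the same kind.
\begin{itemize}
\item Appending a column whose first $j$ entries are arbitrary and whose other entries vanish multiplies $[Z]$ by $x_{j+1}\cdots x_m$.
\item Let $P_i$ be the minimal parabolic subgroup that mixes rows $i$ and $i+1$, and put $d_ig=(g-s_ig)/(x_{i+1}-x_i)$. If $d_i[Z]\ne0$, then $[P_iZ]\sim d_i[Z]$; see~\cite{Joseph,BBM}.
\end{itemize}
For a polynomial $g$ put $\bar g=g(x_1^{-1},\dots,x_m^{-1})$. The usual divided difference $\partial_i=-d_i$ satisfies
\begin{equation}\label{eq:bar}
d_i\bar g=\overline{\partial_ig}\big/(x_ix_{i+1}).
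\end{equation}

We first construct, by induction on $m$, such a set $Z_w$ of $m\times2m$ matrices with
\begin{equation}\label{eq:Zw}
[Z_w]\sim E\,\overline{\Sch_w},\qquad E=\prod_{r=1}^mx_r^{m+r-1}.
\end{equation}
For $m=1$, take the $1\times2$ matrices whose second entry vanishes.

For $m>1$, let $p=w^{-1}(1)$. Let $v\in S_{m-1}$ be obtained from $w$ by deleting the entry $1$ and subtracting $1$ from the other entries. Let $w^{(i)}$ be obtained from $w$ by moving the entry $1$ to position $i$, so that $w^{(p)}=w$. Then
\[
\Sch_{w^{(m)}}=x_1\cdots x_{m-1}\,\Sch_v,\qquad \Sch_{w^{(i)}}=\partial_i\Sch_{w^{(i+1)}}.
\]
Put
\[
E_i=\frac{E}{(x_i\cdots x_m)(x_{i+1}\cdots x_m)}.
\]
Append a zero row to the matrices in $Z_v$, and call the result $Z^{(m)}$. It is stable under upper triangular matrices, and
\[
[Z^{(m)}]=x_m^{2m-2}\,[Z_v]\sim E_m\,\overline{\Sch_{w^{(m)}}}.
\]
For $i=m-1,\dots,p$ put $Z^{(i)}=P_iZ^{(i+1)}$. The monomial $E_{i+1}$ is symmetric in $x_i$ and $x_{i+1}$, and $E_i=E_{i+1}/(x_ix_{i+1})$. So \eqref{eq:bar} gives
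\[
[Z^{(i)}]\sim E_i\,\overline{\Sch_{w^{(i)}}}.
\]
Append two columns to $Z^{(p)}$, one supported in the first $p$ rows and one in the first $p-1$ rows. This multiplies the multidegree by $E/E_p$, and so yields \eqref{eq:Zw}.

Next we use the identity~\cite[Chapters IV and VII]{Macdonald}
\[
F_w(x_1,\dots,x_m)=\frac1{\Delta(x)}\sum_{v\in S_m}\sgn(v)\,v\big(x_1^{m-1}x_2^{m-2}\cdots x_{m-1}\,\Sch_w\big).
\]
Apply the groups $P_i$ to $Z_w$ along a reduced word for the longest element of $S_m$. The result is the irreducible set $Z=GL_m\cdot Z_w$. The corresponding product of the operators $d_i$ antisymmetrizes and divides by $\prod_{r<s}(x_s-x_r)$. Inverting the variables in the identity above, we find
\[
[Z]\sim(x_1\cdots x_m)^m\,\overline{F_w}=\sum_\lambda a_{w\lambda}\,s_{\lambda^\vee}(x_1,\dots,x_m),
\]
where $\lambda^\vee$ is the complement of $\lambda$ in the $m\times m$ square. This polynomial is non-zero, so none of the intermediate ones vanishes.

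The matrices of rank $m$ form a principal $GL_m$-bundle over $\Gr(m,2m)$. Restricting the equivariant class of $Z$ to them sends $s_{\lambda^\vee}$ to $[X_\lambda]$. The restricted class is non-zero, so $Z$ contains matrices of rank $m$. Their row spaces form the required variety.
\end{proof}

\appendix
\renewcommand\thesection{Appendix \Alph{section}:}

\section{The smoothing on a small example}

Take the skew shape $(2,1)/(1)$, so that $k=2$, $n=4$ and $[Y]=[X_{(2)}]+[X_{(1,1)}]$. The two shapes have $l=(3,0)$ and $l=(2,1)$. From (F3),
\begin{align*}
\frac{V_{(2)}}{\Delta(y')\Delta(y'')}&=\frac{y_1^2+y_1y_2+y_2^2}6-\frac{(y_1+y_2)(y_3+y_4)}4+\frac{y_3y_4}2,\\
\frac{V_{(1,1)}}{\Delta(y')\Delta(y'')}&=\frac{y_1y_2}2-\frac{(y_1+y_2)(y_3+y_4)}4+\frac{y_3^2+y_3y_4+y_4^2}6.
\end{align*}
Multiplying $V_\lambda$ by $y_3-y_4$ and integrating over $y_3$ and $y_4$ gives
\[
2\sigma(y_1-y_2)\,\frac{y_1^2+y_1y_2+y_2^2-3\sigma}6
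\qquad\text{and}\qquad
2\sigma(y_1-y_2)\,\frac{y_1y_2+\sigma}2,
\]
in agreement with \eqref{eq:hermite}. Now multiply by $y_1-y_2$ and integrate over $y_1$ and $y_2$. The corrections $-3\sigma$ and $+\sigma$ are cancelled exactly, and both shapes receive the weight $2\sigma^2n^2$, as they should since $f^{(2)}=f^{(1,1)}=1$.

The shapes are told apart by the second moment. By \eqref{eq:explicit}, the average of $y_1^2+y_2^2$ is
\[
2n^2+8\sigma+\frac{2\sigma^2}{n^2}\sum_{\rho\in\lambda}c(\rho),
\]
and the sum of the contents is $1$ for $(2)$ and $-1$ for $(1,1)$.

\section{The classes of Theorem~\ref{t:words} for all of $S_3$}

The table lists the multidegrees, up to positive factors, that occur in the proof of Theorem~\ref{t:words} for $m=3$. We abbreviate $x_1^ax_2^bx_3^c$ to $x^{abc}$. The last column is the resulting class in $\Gr(3,6)$.
\[
\begin{array}{c|c|c|c|c}
w&\Sch_w&[Z_w]&[GL_3\cdot Z_w]&[Y]\\ \hline
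123&1&x^{345}&s_{(3,3,3)}&[X_\emptyset]\\
213&x_1&x^{245}&s_{(3,3,2)}&[X_{(1)}]\\
132&x_1+x_2&x^{245}+x^{335}&s_{(3,3,2)}&[X_{(1)}]\\
231&x_1x_2&x^{235}&s_{(3,2,2)}&[X_{(1,1)}]\\
312&x_1^2&x^{145}&s_{(3,3,1)}&[X_{(2)}]\\
321&x_1^2x_2&x^{135}&s_{(3,2,1)}&[X_{(2,1)}]
\end{array}
\]

\end{document}
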